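\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem*{Rk}{Remark}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\SSS}{\mathbf{S}}
\newcommand{\XX}{\hat{\mathbf{X}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}

\title{Gaussian free field fluctuations and extreme radii\\ of large cells in the Poisson hyperplane tessellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

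\begin{document}
\maketitle

\begin{abstract}
A cell of a stationary, isotropic Poisson hyperplane tessellation of $\RR^d$ is conditioned to have at least the volume of a ball of radius $R$. By the solution of Kendall's problem, its shape tends to a ball as $R\to\infty$. We prove the accompanying central limit theorem in every dimension: divided by $\sqrt R$, the displacement of the boundary converges to a Gaussian free field on the sphere. We also find the exact asymptotics of the amounts by which the inradius and the circumradius differ from $R$. They are a random multiple of $\sqrt R$ for $d=2$, equivalent to $\sqrt{R/2}\,\log R$ for $d=3$, and equivalent to an explicit multiple of $R^{(d-1)/(d+1)}(\log R)^{2/(d+1)}$ for $d\ge4$. Both results extend to the largest cell in a growing window.
\end{abstract}

\noindent\textbf{AMS 2020 Subject Classifications}\quad 60D05 -- 60F17 -- 60G70 -- 60G60 -- 52A22

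\section{Introduction}

\paragraph{The Poisson hyperplane tessellation}
Fix $d\ge2$. Let $B$ be the unit ball of $\RR^d$, $\kappa_d$ its volume, $\SSS$ its boundary and $\sigma$ the uniform probability measure on $\SSS$. We represent the hyperplane $\{x:x\cdot u=t\}$ by the pair $(u,t)\in\SSS\times(0,\infty)$, and take a Poisson process $\XX$ with intensity measure $\sigma(du)\,dt$. A ball of radius $r$ is then hit by $r$ hyperplanes on average. The hyperplanes cut $\RR^d$ into convex polytopes, which form a stationary and isotropic tessellation. We write $\gamma^{(d)}$ for its cell intensity, $Z_0$ for the \emph{zero cell}, which contains the origin, and $\cC$ for the \emph{typical cell} (see \cite[Chapter 10]{SW}).

A convex body $K$ has a centroid $c(K)$, an inradius $r_-(K)$ and a circumradius $r_+(K)$. Its \emph{volume radius} and its \emph{shape} are
\[
v(K):=(\operatorname{vol}(K)/\kappa_d)^{1/d},\qquad \bar K:=(K-c(K))/v(K).
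\]
When $0$ is interior to $K$, its radial function is $\rho_K(u):=\max\{t:tu\in K\}$, $u\in\SSS$.

\paragraph{Large cells}
D.~G.~Kendall conjectured in the 1940s that a planar zero cell of large area is nearly a disc. After a heuristic argument of Miles \cite{Mi}, this was proved by Kovalenko \cite{Ko}, and in all dimensions by Hug, Reitzner and Schneider \cite{HRS}. Hug and Schneider \cite{HS1,HS2} treated other size functionals and the typical cell. Chenavier and Hemsley \cite{CH} began the study of the largest cells in a window, and proposed extremes as a measure of the regularity of a tessellation. They worked in the plane and with the inradius, whose law is explicit. Otto \cite{Ot} extended their Poisson limit theorem to all dimensions and to the volume.

The solutions of Kendall's problem identify the limit shape and bound the probability of a fixed deviation from it. They do not give the actual size of the deviation, or its law. As far as we know, neither has been determined, even in the plane. The closest results concern other conditionings of planar cells. Calka and Schreiber \cite{CS} proved limit theorems for cells of large inradius, and Hilhorst and Calka \cite{HC} analysed many-sided cells by non-rigorous expansions. In statistical mechanics the corresponding question concerns fluctuations around a Wulff shape; see \cite{DH,HJKP} for planar models.

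\subsection{Contributions}
Let $Z_R$ denote either $Z_0$ or $\cC$, conditioned to have volume radius at least $R$. We describe the boundary of a body by the field
\[
\Xi(K):=\sqrt{v(K)}\,\Big(\rho_{\bar K}-\int\rho_{\bar K}\,d\sigma\Big).
\]
Let $(Y_{\ell m})$ be an orthonormal basis of $L^2(\sigma)$ consisting of spherical harmonics, $\ell$ being the degree. Thus $-\Delta Y_{\ell m}=\mu_\ell Y_{\ell m}$ with $\mu_\ell=\ell(\ell+d-2)$. The Sobolev space $H^s(\SSS)$ has the norm $\|f\|_s^2=\sum(1+\mu_\ell)^s\langle f,Y_{\ell m}\rangle^2$. With independent standard Gaussian variables $\xi_{\ell m}$, put
\[
\Xi:=\sum_{\ell\ge2}\sum_m\frac{\xi_{\ell m}\,Y_{\ell m}}{\sqrt{(\ell-1)(\ell+d-1)}}.
\]
This is the Gaussian free field with covariance $(-\Delta-(d-1))^{-1}$, from which the modes of dilation and translation have been removed.

\begin{Th}\label{Th:field}
As $R\to\infty$, the pair $(v(Z_R)-R,\,\Xi(Z_R))$ converges in distribution to $(\mathsf E,\Xi)$, where $\mathsf E$ is a standard exponential variable independent of $\Xi$. The field converges in $C(\SSS)$ when $d=2$, and in $H^{-s}(\SSS)$ for every $s>(d-3)/2$ when $d\ge3$.
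\end{Th}

The range of $s$ is optimal, since $\Xi\notin H^{-(d-3)/2}(\SSS)$ almost surely.

\paragraph{The inradius and the circumradius}
For $d\ge3$ the limit $\Xi$ is not a function, and Theorem~\ref{Th:field} does not determine the extremes of the boundary. Their scale turns out to be
\[
\Theta_R:=\begin{cases}\sqrt{R/2}\;\log R,& d=3,\\ c_d\,R^{\frac{d-1}{d+1}}(\log R)^{\frac2{d+1}},& d\ge4,\end{cases}
\]
where
\begin{equation}\label{eq:cd}
c_d:=\beta^{\frac{d-1}{d+1}}\Big(\frac{d(d-1)\kappa_d}{2\kappa_{d-1}}\Big)^{\frac2{d+1}},\qquad
\beta:=\int_0^\infty\Big((1+t^{d-1})^{\frac1{d-1}}-t\Big)\,dt.
\end{equation}
For $f\in C(\SSS)$ we also put $\cM(f):=\min_{x\in\RR^d}\max_{u\in\SSS}(f(u)-x\cdot u)$.

\begin{Th}\label{Th:radii}
Let $R\to\infty$.
\begin{enumerate}[(i)]
\item If $d=2$, then $R^{-1/2}\big(R-r_-(Z_R),\,r_+(Z_R)-R\big)$ converges in distribution to $(\cM(-\Xi),\cM(\Xi))$.
\item If $d\ge3$ and $d_{\mathrm H}$ denotes the Hausdorff distance, then each of
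\[
\frac{R-r_-(Z_R)}{\Theta_R},\qquad\frac{r_+(Z_R)-R}{\Theta_R},\qquad\frac{d_{\mathrm H}(Z_R,\,c(Z_R)+RB)}{\Theta_R}
\]
converges to $1$ in probability.
\end{enumerate}
\end{Th}

\paragraph{The largest cell in a window}
Let $\mathbf W_\lambda$ be the centred ball of volume $\lambda$, and let $C_\lambda$ be the cell of largest volume among those with incentre in $\mathbf W_\lambda$. Define $a_\lambda$ by $\gamma^{(d)}\lambda\,\PP(v(\cC)\ge a_\lambda)=1$.

\begin{Th}\label{Th:window}
As $\lambda\to\infty$, the pair $(v(C_\lambda)-a_\lambda,\,\Xi(C_\lambda))$ converges in distribution, in the spaces of Theorem~\ref{Th:field}, to $(\mathsf G,\Xi)$, where $\mathsf G$ is a standard Gumbel variable independent of $\Xi$. Moreover, Theorem~\ref{Th:radii} holds with $C_\lambda$ in place of $Z_R$ and with $R=\log\lambda$.
\end{Th}

The largest inradius in the window stays within a tight distance of $\log\lambda$ \cite{CH,Ot}. Hence, with probability tending to one, the cell of largest volume is not the cell of largest inradius.

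\paragraph{Methods}
The proofs combine two exact properties of the model. First, moving each hyperplane $(u,t)$ to $(u,t+\psi(u))$ changes the law of $\XX$ away from the origin only by a constant factor. This gives an integration by parts formula, from which the surface area measure of the cell is asymptotically Gaussian. Secondly, the law of $Z_0$ is log-concave with respect to Minkowski addition. Together with a new stability estimate for the Brunn--Minkowski inequality, this lets us pass from the surface area measure to the boundary. That step is the main difficulty: the two are related by a Monge--Amp\`ere operator, and for $d\ge3$ the deterministic bound on its nonlinear part exceeds the fluctuations. We show that the nonlinear part is nevertheless almost constant.

Several general ideas are borrowed. Concentration is derived from the Pr\'ekopa--Leindler inequality in \cite{Ma,BL}. The second variation of volume is treated as a Dirichlet form in \cite{Co,KM}. Proving Gaussian fluctuations by a change of variables is familiar from random matrices \cite{Jo}, and our comparison of maxima follows \cite{Cha,NPV}. The extremal profiles behind \eqref{eq:cd} are the radial Monge--Amp\`ere solutions which are also extremal in the Alexandrov estimates of Jin, Tu and Xiong \cite{JTX}.

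\begin{Rk}
Isotropy is used to centre the radial function. We do not treat other directional distributions or other size functionals.
\end{Rk}

\subsection{Layout}
Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:conc} proves the concentration estimates and bounds the distance to the ball. Theorem~\ref{Th:field} is proved in Section~\ref{sec:field}, Theorem~\ref{Th:radii} in Section~\ref{sec:radii} and Theorem~\ref{Th:window} in Section~\ref{sec:window}. Two deterministic lemmas are left to the appendix.

\section{Preliminaries}\label{sec:prel}
\subsection*{Notation}
\begin{itemize}
\item We put $n:=d-1$. The letters $c,C$ denote positive constants which may depend on $d$ and on parameters declared fixed. We always take $R$ large, and $0<H\le H_0$ with $H_0=H_0(d)$ small.
\item Integrals over $\SSS$ and the product $\langle\cdot,\cdot\rangle$ refer to $\sigma$, and $\nabla$ is the derivative on $\SSS$. The projection onto the harmonics of degree at most $\ell$ is $\Pi_\ell$. We put $L:=-\Delta-n$ and $Q(\psi,\chi):=\langle\psi,L\chi\rangle$. The form $Q$ is positive semidefinite on functions of mean zero.
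\item Functions on $\SSS$ are extended with homogeneity one unless stated otherwise, and $D$ is the Euclidean derivative. At $u\in\SSS$ we have $D\psi=\psi u+\nabla\psi$, and $D^2\psi=\nabla^2\psi+\psi I$ on $u^\perp$.
\item For a body $K$ we write $h=h_K$ for the support function, $g=1/\rho$ for the gauge, and $\tilde\rho:=\rho-\int\rho$. With $\nu$ the outer unit normal, the normalised surface area measure is
\begin{equation}\label{eq:S}
S_K(\psi):=\frac1{d\kappa_d}\int_{\partial K}\psi(\nu)\,d\mathcal H^{n}=\int\psi(Dg)\,\rho^d\,d\sigma .
\end{equation}
\item We let $\cK_H$ be the set of convex bodies with $(1-H)B\subset K\subset(1+H)B$, and $\cN_H$ the set of $K\in\cK_H$ with $K=\bar K$.
\item Fix a smooth function $k\ge0$ on $[0,\infty)$, equal to $1$ near $0$ and vanishing beyond $1$. For $x\in\SSS$ and small $\delta$, let $k_{x,\delta}(u)$ be the probability density proportional to $k(|u-x|/\delta)$. When $d=3$, let $\psi_{x,\delta}$ be the solution with mean zero of $-\Delta\psi_{x,\delta}=k_{x,\delta}-1$.
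\end{itemize}

\begin{Rk}
Let $K\in\cK_H$ and let $\nu$ be an outer unit normal at $\rho(u)u$. Then
\begin{equation}\label{eq:normal}
u\cdot\nu=h(\nu)/\rho(u),\qquad|u-\nu|\le2\sqrt H,\qquad \rho(u)\le h(u)\le\max_{|u'-u|\le2\sqrt H}\rho(u').
\end{equation}
Where the derivatives exist, $Dg(u)=\nu/h(\nu)$ and $Dh(\nu)=\rho(u)u$. Hence
\begin{equation}\label{eq:lip}
|Dg(u)-u|\le C\sqrt H,\qquad\text{and $\rho,g,h$ are $C\sqrt H$-Lipschitz on $\SSS$.}
\end{equation}
If $K\in\cN_H$, then $\int\rho^d=1$ and $\int\rho^{d+1}u=0$. In particular $\int\rho=1+O(H^2)$.
\end{Rk}

\begin{Rk}
Let $G(\delta)$ equal $1$, $\log(1/\delta)$ or $\delta^{2-n}$ according as $n=1$, $n=2$ or $n\ge3$. This is the order of the Green function of $\SSS$ at distance $\delta$, so that
\begin{equation}\label{eq:kernel}
\|k_{x,\delta}\|_0^2\le C\delta^{-n},\qquad\|k_{x,\delta}\|_{-1}^2\le C\,G(\delta).
\end{equation}
For $d=3$ the Green function is $-2\log|u-x|$ plus a constant. Put $\omega_x(u):=(\delta^2+|u-x|^2)^{-1/2}$. Convolution with $k_{x,\delta}$ gives $\|\psi_{x,\delta}\|_0\le C$, $\|\psi_{x,\delta}\|_\infty\le C\log(1/\delta)$ and
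\begin{equation}\label{eq:log}
|D\psi_{x,\delta}|\le C\omega_x,\qquad|D^2\psi_{x,\delta}|\le C\omega_x^2,\qquad Q(\psi_{x,\delta},\psi_{y,\delta})=2\log\frac1{\delta+|x-y|}+O(1).
\end{equation}
Over distances $O(\delta)$, the weight $\omega_x$ changes by a bounded factor.
\end{Rk}

\paragraph{The solution of Kendall's problem}
Put $p(x):=\PP(v(Z_0)\ge x)$. We use the following results of \cite{HRS} and \cite[Theorems 1 and 2]{HS1}: for every fixed $H$ there is $c>0$ such that
\begin{equation}\label{eq:Kendall}
\lim_{x\to\infty}x^{-1}\log p(x)=-1,\qquad\PP\big(\bar Z_0\notin\cN_H\mid v(Z_0)\ge R\big)\le e^{-cR}\quad\text{for large }R.
\end{equation}
By stationarity, the law of $Z_0-c(Z_0)$ has a density proportional to $v^d$ with respect to that of $\cC-c(\cC)$, and given $Z_0-c(Z_0)$ the point $-c(Z_0)$ is uniform in this body (see \cite[Theorem 10.4.1]{SW}). By \eqref{eq:Kendall}, $v/R\to1$ in probability for the conditioned zero cell. Hence the two versions of $Z_R-c(Z_R)$ are at total variation distance $o(1)$, and it is enough to treat the zero cell.

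In Sections~\ref{sec:conc}--\ref{sec:radii} we shrink space by the factor $R$. Thus $\XX$ has intensity $R\,\sigma(du)\,dt$, its zero cell is called $Z$, and
\[
\PP(v(Z)\ge x)=p(Rx),\qquad\PP_R:=\PP(\,\cdot\mid v(Z)\ge1),\qquad\Xi_R:=\sqrt R\,\tilde\rho_{\bar Z}.
\]

\section{Concentration of the shape}\label{sec:conc}
\subsection{Intermediary results}
For shapes $K_0,K_1$ and $s\in[0,1]$, put $K_s:=(1-s)K_0+sK_1$ and
\[
\df_s(K_0,K_1):=v(K_s)-1,\qquad\df:=\df_{1/2}.
\]
By the Brunn--Minkowski inequality, $\df_s$ is nonnegative and concave in $s$. We write $\rho_s,h_s,g_s$ for the functions attached to $K_s$.

\begin{Le}\label{Le:PL}
\begin{enumerate}[(i)]
\item The function $p$ is log-concave, hence continuous on $(0,\infty)$. Uniformly in $x\ge-1/2$,
\[
\PP(v(Z)\ge1+x)=e^{-(1+o(1))Rx}\,\PP(v(Z)\ge1).
\]
\item Uniformly over $s\in(0,1)$ and Borel sets of shapes $\cA_0,\cA_1$,
\[
\PP_R(\bar Z\in\cA_0)^{1-s}\,\PP_R(\bar Z\in\cA_1)^{s}\le\exp\Big(-(1+o(1))R\inf_{\cA_0\times\cA_1}\df_s\Big).
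\]
\end{enumerate}
\end{Le}

We call a function $F$ on $\cN_H$ \emph{$\Lambda$-stable} if $|F(K_1)-F(K_0)|\le\Lambda\sqrt{\df(K_0,K_1)}$ for all $K_0,K_1\in\cN_H$. The linearisation of $S_K(\psi)$ at the ball is $-\langle\rho_K,L\psi\rangle$, up to a constant. Its nonlinear part is therefore
\[
T_\psi(K):=S_K(\psi)+\langle\rho_K,L\psi\rangle .
\]
The next proposition assumes no bound on the curvature, and so it applies to polytopes.

\begin{Prop}\label{Prop:stable}
On $\cN_H$ the following hold.
\begin{enumerate}[(i)]
\item For smooth $f$ of mean zero, $\langle\rho_K,f\rangle$ is $C(\|f\|_{-1}+\sqrt H\|f\|_0)$-stable. If $f$ is a harmonic of degree one, it is $C\sqrt H\|f\|_0$-stable.
\item For fixed smooth $\psi$, the function $T_\psi$ is $C\sqrt H$-stable. If $d=3$ and $\psi=\psi_{x,\sqrt H}$, it is $C$-stable.
\item For every $\eta>0$ there is $C_\eta$ such that
\[
\|\rho_1-\rho_0\|_0\le(\eta+C\sqrt H)\sqrt{\df(K_0,K_1)}+C_\eta\|\tilde\rho_1-\tilde\rho_0\|_{-d}.
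\]
\end{enumerate}
\end{Prop}

Let $\PP_{R,H}$ be the law of $\bar Z$ under $\PP_R$, given that $\bar Z\in\cN_H$. It is rotation invariant. Hence $\langle\rho_K,f\rangle$ and $T_\psi$ are centred under $\PP_{R,H}$ whenever $f$ and $\psi$ have mean zero.

\begin{Le}\label{Le:conc}
If $\PP_R(\bar Z\in\cN_H)\ge1/2$ and $F$ is $\Lambda$-stable and centred, then for all $y>0$
\[
\PP_{R,H}\big(\sqrt R\,|F|\ge y\Lambda\big)\le Ce^{-cy^2}.
\]
\end{Le}

\begin{Prop}\label{Prop:apriori}
For a large constant $C_0$, let $H_R/C_0$ equal $(\log R/R)^{1/2}$, $R^{-1/2}\log R$ or $(\log R/R)^{2/(d+1)}$ according as $d=2$, $d=3$ or $d\ge4$. Then
\[
\PP_R\big(\|\rho_{\bar Z}-1\|_\infty\ge H_R\big)\le R^{-10}.
\]
\end{Prop}

\subsection*{Proofs}
\begin{proof}[Proof of Lemma~\ref{Le:PL}]
Let $\cA_0,\cA_1$ be Borel sets of convex bodies such that $v((1-s)K_0+sK_1)\ge x$ whenever $K_i\in\cA_i$. We claim that
\begin{equation}\label{eq:PL}
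\PP(Z\in\cA_0)^{1-s}\,\PP(Z\in\cA_1)^s\le\PP(v(Z)\ge x).
\end{equation}
Partition $\SSS$ into finitely many sets of positive measure and diameter at most $1/m$. Replace the normal of each hyperplane by a representative $u_j$ of its set. The new zero cell $Z^m$ converges to $Z$ almost surely. It equals $P(t):=\{y:y\cdot u_j\le t_j\text{ for all }j\}$, where the $t_j$ are independent exponential variables. Their joint law is log-concave, and
\[
P((1-s)t+st')\supset(1-s)P(t)+sP(t').
\]
So the Pr\'ekopa--Leindler inequality gives \eqref{eq:PL} for $Z^m$. To pass to the limit we may take the $\cA_i$ compact, by inner regularity. They then have open neighbourhoods which satisfy the assumption with $x-\eta$ in place of $x$. The portmanteau theorem and $\eta\downarrow0$ give \eqref{eq:PL}.

With $\cA_i=\{v\ge x_i\}$, \eqref{eq:PL} and the Brunn--Minkowski inequality show that $-\log p$ is convex. By \eqref{eq:Kendall} its slope tends to $1$, which proves (i). A body $K$ with $v(K)\ge1$ contains a translate of $\bar K$. Thus (ii) follows from (i) and from \eqref{eq:PL} for the sets $\{K:v(K)\ge1,\ \bar K\in\cA_i\}$.
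\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:stable}]
All quantities in the statement are continuous in $K_0$ and $K_1$. At the cost of replacing $\cN_H$ by $\cN_{2H}$, we may therefore assume that both bodies are smooth with positive curvature. Then $g=g_s$ is smooth in $(s,u)$, and $A:=\nabla^2g+gI$ is positive definite. The bounds \eqref{eq:lip} hold for every $K_s$.

\smallskip
\emph{Step 1: derivatives along $K_s$.} Put $z:=\partial_s\log\rho=-\partial_sg/g$ and $a:=h_1-h_0$. We have $h_s(Dg_s(x))=1$ and $Dh_s(Dg_s(x))=x/g_s(x)$. Differentiating the first identity in $s$ and using Euler's relation gives $z=a(Dg)$. In particular $|z|\le CH$.

For smooth $\psi$ put $\zeta:=\psi(Dg)$. Both $z$ and $\zeta$ are homogeneous of degree zero, and $\partial_sDg=-zDg-g\nabla z$ on $\SSS$. Writing $\top$ for the projection onto $u^\perp$, we get
\begin{equation}\label{eq:zeta}
\partial_s\zeta=-z\zeta-g\,D\psi(Dg)\cdot\nabla z,\qquad\nabla\zeta=A\,(D\psi(Dg))^\top.
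\end{equation}
For $\psi=a$ these identities give
\begin{equation}\label{eq:zdot}
\partial_sz=-z^2-g\,A^{-1}(\nabla z,\nabla z).
\end{equation}
Define
\[
\cD:=\int A^{-1}(\nabla z,\nabla z),\qquad N^2:=\max_{0\le s\le1}\big(\cD+\|z\|_0^2\big).
\]
We have $|\nabla z|^2\le\tr A\cdot A^{-1}(\nabla z,\nabla z)$ and $\tr A=\Delta g+ng$. So for any Lipschitz function $w$, the Cauchy--Schwarz inequality and an integration by parts give
\begin{equation}\label{eq:weak}
\Big(\int|w||\nabla z|\Big)^2\le\cD\int w^2\tr A\le C\cD\Big(\int w^2+\sqrt H\int|w||\nabla w|\Big).
\end{equation}
For a smooth tangent field $Y$, two integrations by parts give in the same way
\begin{equation}\label{eq:sharp}
\Big(\int\nabla z\cdot Y\Big)^2\le\cD\int A(Y,Y)\le\cD\Big(\int|Y|^2+CH\|Y\|_{C^2}^2\Big).
\end{equation}

\emph{Step 2: $N^2\le C\df$.} The function $V(s):=\int\rho_s^d=v(K_s)^d$ is a polynomial of degree at most $d$. By concavity, $1\le v(K_s)\le1+2\df$. Hence $|V''|\le C\df$ on $[0,1]$. By \eqref{eq:zdot}, $V''=d\int\rho^d\big(nz^2-gA^{-1}(\nabla z,\nabla z)\big)$, so that
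\begin{equation}\label{eq:garding}
\cD\le(n+CH)\|z\|_0^2+C\df .
\end{equation}
As $\df\le CH$, this already gives $N\le C\sqrt H$. We now bound $z$ in three ranges of degrees.

Put $m(s):=\int\rho_s^{d+1}u$. Then $V(0)=V(1)$ and $m(0)=m(1)$, while $|V''|+|m''|\le CN^2$ by \eqref{eq:zdot}. Rolle's theorem gives $|V'|+|m'|\le CN^2$. Since $V'=d\int\rho^dz$ and $m'=(d+1)\int\rho^{d+1}zu$, it follows that
\begin{equation}\label{eq:low}
\|\Pi_1z\|_0\le C\sqrt H\,N.
\end{equation}

Next, \eqref{eq:weak} with $w=1$ gives $\int|\nabla z|\le CN$. With $w=z$ it gives $J^2\le CN^2(N^2+J)$ for $J:=\int|z||\nabla z|$, so $J\le CN^2$. Thus $z/N$ and its square are bounded in $W^{1,1}(\SSS)$. By the Rellich and Sobolev theorems, $z/N$ lies in a set, depending only on $d$, which is precompact in $L^1$ and bounded in some $L^q$ with $q>2$. This set is precompact in $L^2$. Hence there are constants $\eta_\ell\to0$ with
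\begin{equation}\label{eq:high}
\|z-\Pi_\ell z\|_0\le\eta_\ell N.
\end{equation}

Finally let $y:=(\Pi_\ell-\Pi_1)z$, and take $Y=\nabla(-\Delta)^{-1}y$ in \eqref{eq:sharp}. Since $\mu_2=2d$, we get $\|y\|_0^2\le(\frac1{2d}+C_\ell H)\cD$. Adding the three ranges and using \eqref{eq:garding},
\[
\|z\|_0^2\le\frac{\cD}{2d}+(\eta_\ell^2+C_\ell H)N^2\le\tfrac12\|z\|_0^2+C\df+(\eta_\ell^2+C_\ell H)N^2.
\]
By \eqref{eq:garding} again, $N^2\le C\df+C(\eta_\ell^2+C_\ell H)N^2$. We choose $\ell$ large and then $H_0$ small, and obtain $N^2\le C\df$.

\smallskip
\emph{Step 3: conclusion.} We bound derivatives in $s$ by multiples of $N$. For (i), write $f=-\Delta\psi$. Then
\[
\partial_s\langle\rho,f\rangle=\int(\rho\nabla z+z\nabla\rho)\cdot\nabla\psi .
\]
We apply \eqref{eq:weak} with $w=|\nabla\psi|$, noting that $\|\nabla\psi\|_0\le C\|f\|_{-1}$ and $\|\nabla^2\psi\|_0\le C\|f\|_0$. This gives the first claim. Since $\|\partial_s\rho-z\|_0\le CHN$, the second claim follows from \eqref{eq:low}. Likewise (iii) follows from \eqref{eq:low} for degree zero and from \eqref{eq:high} for degrees above $\ell$. The remaining degrees are bounded by the last term in (iii).

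For (ii), \eqref{eq:S} and \eqref{eq:zeta} give
\[
\partial_sT_\psi=\int z\,\big[n\rho^d\psi(Dg)-n\rho\psi+\nabla\rho\cdot\nabla\psi\big]+\int\nabla z\cdot\big[\rho\,D\psi(u)-\rho^{n}D\psi(Dg)\big].
\]
For fixed $\psi$ both brackets are $O(\sqrt H)$ by \eqref{eq:lip}, and we use $\int|z|+\int|\nabla z|\le CN$. Now let $\psi=\psi_{x,\delta}$ with $\delta=\sqrt H$. By \eqref{eq:lip} and \eqref{eq:log}, the first bracket is bounded and the second is at most $Cw$ with $w:=\delta\omega_x^2$. Since $\int w^2\le C$ and $\delta|\nabla w|\le Cw$, \eqref{eq:weak} gives $|\partial_sT_\psi|\le CN$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Le:conc}]
Let $m$ be a median of $F$ under $\PP_{R,H}$. Apply Lemma~\ref{Le:PL}(ii) with $s=1/2$ to the subsets $\{F\le m\}$ and $\{F\ge m+y\Lambda/\sqrt R\}$ of $\cN_H$. The first has probability at least $1/4$, and $\df\ge y^2/R$ on their product. So the second has probability at most $4e^{-y^2}$. The same holds for $-F$. Integrating these tails shows that $|m|\le C\Lambda/\sqrt R$.
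\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:apriori}]
Let $H_R\le H\le H_0$ and suppose that $\PP_R(\bar Z\in\cN_H)\ge1/2$. Put $\delta:=\eta\sqrt H$ with $\eta$ a small constant, and take a $\delta$-net of $\SSS$ with $O(H^{-n/2})$ points $x$. By \eqref{eq:lip}, every body in $\cN_H$ satisfies
\[
\|\rho-1\|_\infty\le\max_x|\langle\rho,k_{x,\delta}-1\rangle|+H/4.
\]
By Proposition~\ref{Prop:stable}(i) and \eqref{eq:kernel}, each of these averages is $C\,G(\sqrt H)^{1/2}$-stable. Lemma~\ref{Le:conc} then gives
\[
\PP_R\big(\bar Z\in\cN_H\setminus\cN_{H/2}\big)\le CH^{-n/2}\exp\big(-cRH^2/G(\sqrt H)\big)\le R^{-11}
\]
if $C_0$ is large. We apply this successively to $H=2^jH_R$, decreasing $j$ to $0$ from the largest value with $H\le H_0$. The induction starts by \eqref{eq:Kendall} and has $O(\log R)$ steps.
\end{proof}

\section{Asymptotics for the fluctuation field}\label{sec:field}
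From now on $H:=H_R$, except in the appendix.

\subsection{Gaussian approximation}
For $\psi\in C(\SSS)$, let $\XX+\psi:=\{(u,t+\psi(u)):(u,t)\in\XX\}$. This is a Poisson process with intensity $R\,\sigma(du)\,dt$ on $\{t>\psi(u)\}$. Let $F$ be a bounded functional which vanishes on every configuration having a point with $t\le\|\psi\|_\infty$. Comparing the probabilities that $\XX+\psi$ and $\XX$ have no such point, we get
\begin{equation}\label{eq:shift}
\EE F(\XX+\psi)=e^{R\int\psi}\;\EE F(\XX).
\end{equation}
We use \eqref{eq:shift} for a finite family $(\psi_i)$ of smooth functions of mean zero, in two cases.
\begin{enumerate}[(a)]
\item The family is fixed. We then put $e_R:=\sqrt H$.
\item We have $d=3$ and $\psi_i=\psi_{x_i,\sqrt H}$, with any number of points $x_i$. We then put $e_R:=1$.
\end{enumerate}
Define $m_i:=S_Z(\psi_i)/S_Z(1)$ and $X_i:=-\sqrt R\,m_i$. These depend only on $\bar Z$. Let $\Gamma$ be a centred Gaussian vector with covariance $Q_{ij}:=Q(\psi_i,\psi_j)$.

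\begin{Prop}\label{Prop:gauss}
Let $\varphi$ be a $C^2$ function with $|\varphi|\le1$, whose partial derivatives satisfy $\sum_i|\varphi_i|\le M_1$ and $\sum_{i,j}|\varphi_{ij}|\le M_2$. In both cases,
\[
|\EE_R\varphi(X)-\EE\varphi(\Gamma)|\le C\big(e_RM_2+M_1R^{-1/2}\log R+R^{-10}\big).
\]
In case (b), $C$ does not depend on the points $x_i$ or on their number.
\end{Prop}

\subsection*{Proofs}
\begin{proof}[Proof of Proposition~\ref{Prop:gauss}]
With $\tau(y):=\min(1,(2-y)_+)$, define the cut-off
\[
\xi:=\tau\Big(\frac{\|\rho_{\bar Z}-1\|_\infty}H\Big)\,\tau\Big(\frac{v(Z)-1}H\Big)\,\tau\Big(\frac{10|c(Z)|}{v(Z)}\Big).
\]
If $\xi>0$ and $v(Z)\ge1$, then $Z-c(Z)\in\cK_{5H}$ and $\frac12B\subset Z\subset2B$. By Proposition~\ref{Prop:apriori} and Lemma~\ref{Le:PL}(i), the arguments of the first two factors are less than $1$ outside an event of $\PP_R$-probability $O(R^{-10})$. Given $Z-c(Z)$, the point $-c(Z)/v(Z)$ is uniform in $\bar Z$. So the conditional mean of the third factor is a positive constant when $\bar Z\in\cN_{2H}$. Consequently $\EE_R\xi\ge c$, and the laws of $X$ under $\PP_R$ and under $\tilde\PP:=\xi\,\PP_R/\EE_R\xi$ differ by $O(R^{-10})$ in total variation.

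\smallskip
\emph{Step 1: integration by parts.} Let $\partial_\psi$ denote the right derivative at $s=0$ along $\XX+s\psi$. Let $F_0$ be $\xi$ times a $C^1$ function of $X$. Let $\alpha$ be a bounded smooth function vanishing on $(-\infty,1]$, and put $F:=\alpha(v(Z))F_0$. We set $F=0$ on configurations with a point in $\{t\le0\}$.

Near the support of $F$ the cell lies between two fixed centred balls. There it moves at bounded speed in the Hausdorff metric, and all functionals involved are Lipschitz; for $S_Z(\psi_i)$ this holds because it is a difference of mixed volumes. So $s\mapsto F(\XX+s\psi)$ is Lipschitz, with a deterministic constant. Almost surely $Z$ is a simple polytope touched only by its facet hyperplanes. Then $v$, $c$ and $S_Z$ are smooth for small $s$, and $\|\rho_{\bar Z}-1\|_\infty$ is a maximum of finitely many smooth functions. Thus $\partial_\psi F$ exists, and differentiating \eqref{eq:shift} gives
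\[
\EE\,\partial_\psi F=R\Big(\int\psi\Big)\,\EE F.
\]
We apply this to $(\psi_i,F)$ and to $(1,m_iF)$, and subtract; here and below $\partial_1$ refers to the constant function $1$. Since $\partial_\psi v=S_Z(\psi)/v^n$, the operator $\mathcal V_i:=\partial_{\psi_i}-m_i\partial_1$ annihilates $v$, so the terms with $\alpha'$ cancel. Letting $\alpha$ increase to the indicator of $(1,\infty)$, we obtain
\[
\EE_R\big[Rm_iF_0+\mathcal V_iF_0-F_0\,\partial_1m_i\big]=0.
\]
For $F_0=\xi\varphi_i(X)$ this reads
\begin{equation}\label{eq:ibp}
\EE_R[\xi X_i\varphi_i]=-\sum_j\EE_R[\xi\varphi_{ij}\mathcal V_im_j]+R^{-1/2}\,\EE_R\big[\varphi_i\,(\mathcal V_i\xi-\xi\,\partial_1m_i)\big].
\end{equation}

\emph{Step 2: the coefficients.} The form $\mathcal B(\psi,\chi):=\partial_\psi S_Z(\chi)$ is bilinear, and
\[
\mathcal V_im_j=\frac{\mathcal B(\psi_i-m_i,\psi_j-m_j)}{S_Z(1)},\qquad\partial_1m_i=\frac{\mathcal B(1,\psi_i-m_i)}{S_Z(1)}.
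\]
On the support of $\xi$ we have $S_Z(1)=1+O(H)$. We also have $|m_i|\le C\sqrt H$ by \eqref{eq:S} and \eqref{eq:lip}, using $\int\omega_x\le C$ in case (b). Since $Q(\psi_i,1)=0$ and $Q_{ij}=O(\log R)$, Lemma~\ref{Le:second} in the appendix gives
\[
\mathcal V_im_j=-Q_{ij}+O(e_R),\qquad\partial_1m_i=O(1).
\]
The third factor of $\xi$ has derivatives $O(1+\|\psi_i\|_\infty)=O(\log R)$. The first two have derivatives $O(H^{-1}\log R)$, which vanish outside an event of probability $O(R^{-10})$. Summing \eqref{eq:ibp} over $i$, we get
\begin{equation}\label{eq:stein}
\Big|\tilde\EE\Big[\sum_iX_i\varphi_i(X)-\sum_{i,j}Q_{ij}\varphi_{ij}(X)\Big]\Big|\le C\big(e_RM_2+M_1R^{-1/2}\log R\big).
\end{equation}
This estimate does not use the bound on $|\varphi|$.

\smallskip
\emph{Step 3: interpolation.} Take $\Gamma$ independent of $X$, and put $Y_t:=\sqrt t\,X+\sqrt{1-t}\,\Gamma$. Gaussian integration by parts gives
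\[
\frac d{dt}\tilde\EE\varphi(Y_t)=\frac12\,\tilde\EE\Big[t^{-1/2}\sum_iX_i\varphi_i(Y_t)-\sum_{i,j}Q_{ij}\varphi_{ij}(Y_t)\Big].
\]
Given $\Gamma$, apply \eqref{eq:stein} to $x\mapsto t^{-1}\varphi(\sqrt t\,x+\sqrt{1-t}\,\Gamma)$, whose derivative bounds are $t^{-1/2}M_1$ and $M_2$. Integration over $t\in(0,1)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:field}]
We first show that $\Xi_R\to\Xi$. Let $Y$ be a harmonic of degree $\ell\ge2$, and put $\psi:=Y/(\mu_\ell-n)$, so that $L\psi=Y$. Then
\[
\langle\Xi_R,Y\rangle=-\sqrt R\,S_{\bar Z}(\psi)+\sqrt R\,T_\psi(\bar Z).
\]
The last term tends to $0$ in probability by Proposition~\ref{Prop:stable}(ii) and Lemma~\ref{Le:conc}, and $S_{\bar Z}(1)\to1$. By case (a) of Proposition~\ref{Prop:gauss}, the coefficients $\langle\Xi_R,Y_{\ell m}\rangle$ with $\ell\ge2$ converge jointly to independent centred Gaussian variables. Their variances are $1/(\mu_\ell-n)=1/((\ell-1)(\ell+d-1))$. The coefficients of degree one tend to $0$ by Proposition~\ref{Prop:stable}(i) and Lemma~\ref{Le:conc}, and that of degree zero vanishes. It remains to prove tightness, which we may do under $\PP_{R,H}$.

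Let $d\ge3$. By Proposition~\ref{Prop:stable}(i) and Lemma~\ref{Le:conc}, the second moment of $\langle\Xi_R,Y_{\ell m}\rangle$ is at most $C\ell^{-2}$ for $1\le\ell\le H^{-1/2}$. For higher degrees we use $\|\Xi_R\|_0^2\le RH^2$. Hence
\[
\EE_{R,H}\|\Xi_R\|_{-s}^2\le C\sum_{\ell\ge1}\ell^{d-4-2s}+CRH^{2+s}.
\]
This is bounded for every $s>(d-3)/2$. Tightness follows from the compactness of the Sobolev embeddings.

Let $d=2$ and $\delta:=R^{-1/3}$. By \eqref{eq:lip}, the function $x\mapsto\langle\Xi_R,k_{x,\delta}\rangle$ is within $C\delta\sqrt{RH}=o(1)$ of $\Xi_R$. It has mean zero on $\SSS$. For $f=k_{x,\delta}-k_{y,\delta}$ we have
\[
\|f\|_{-1}^2\le C|x-y|,\qquad H\|f\|_0^2\le CH\delta^{-1}\min(1,|x-y|/\delta)^2\le C|x-y|^{1/4},
\]
because $H\delta^{-5/4}\le1$. By Lemma~\ref{Le:conc}, its increments are sub-Gaussian at scale $C|x-y|^{1/8}$. Kolmogorov's criterion gives tightness in $C(\SSS)$.

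In the original scale, $\Xi(Z_R)$ has the law of $\sqrt{v(Z)}\,\Xi_R$ under $\PP_R$, so it also tends to $\Xi$. Finally, for $y\ge0$ and Borel $\mathcal F$,
\[
\PP\big(v(Z_R)\ge R+y,\ \Xi(Z_R)\in\mathcal F\big)=\frac{p(R+y)}{p(R)}\,\PP\big(\Xi(Z_{R+y})\in\mathcal F\big).
\]
The ratio tends to $e^{-y}$ by Lemma~\ref{Le:PL}(i). This gives the joint convergence.
\end{proof}

\section{Asymptotics for the inradius and the circumradius}\label{sec:radii}
The centres of the inball and of the circumball are free to move. We therefore need the extremes of the boundary in every part of the sphere.

\begin{Prop}\label{Prop:max}
Let $d\ge3$ and let $U\subsetneq\SSS$ be a fixed closed cap of positive radius. For either sign, in $\PP_R$-probability,
\[
\frac R{\Theta_R}\,\max_{u\in U}\;\pm\big(\rho_{\bar Z}(u)-1\big)\longrightarrow1.
\]
\end{Prop}

For $d=3$ an extreme value is built up from all scales, as for a logarithmically correlated Gaussian field. For $d\ge4$ it comes from a single dent or peak, whose cost is given by the nonlinear variational problem of Lemma~\ref{Le:var} in the appendix.

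\subsection*{Proofs}
\begin{proof}[Proof of Proposition~\ref{Prop:max} for $d=3$]
Put $\delta:=\sqrt H$ and $N:=\lceil1/\delta\rceil$, so that $\log N\sim\frac14\log R$. Let $(x_i)$ be the image of an $N\times N$ grid under a fixed bi-Lipschitz map from a square onto $U$, and take $\psi_i:=\psi_{x_i,\delta}$.

We use the following consequence of \cite[Theorem 1.2]{DRZ}. If a centred Gaussian field on $\{1,\dots,N\}^2$ has covariance $\log N-\log_+|i-j|+O(1)$ uniformly, then its maximum divided by $\log N$ tends to $2$ in probability. By \eqref{eq:log} this applies to $\pm\Gamma/\sqrt2$. So $\max_i\pm\Gamma_i/\log R\to1/\sqrt2$.

Put $\vartheta:=\sqrt{\log R}$ and $F(X):=\vartheta^{-1}\log\sum_ie^{\pm\vartheta X_i}$. This differs from $\max_i\pm X_i$ by $O(\vartheta)$, and it satisfies $\sum|F_i|=1$ and $\sum|F_{ij}|\le2\vartheta$. Let $\varphi$ be a fixed smooth, compactly supported function of $F/\log R$. Then $M_1,M_2=O(1/\vartheta)$. Case (b) of Proposition~\ref{Prop:gauss} therefore shows that
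\begin{equation}\label{eq:maxX}
\max_i\pm X_i/\log R\longrightarrow1/\sqrt2\qquad\text{in probability.}
\end{equation}

Now put $\delta':=\delta(\log R)^{-1/4}$, and take a $\delta'$-net of $U$ with $O(R)$ points. For a point $y$ of the net and $|y-x_i|\le C\delta$, let
\[
f:=k_{y,\delta'}-1-L\psi_i=k_{y,\delta'}-k_{x_i,\delta}+2\psi_i.
\]
Then
\begin{equation}\label{eq:compare}
\langle\rho_{\bar Z},k_{y,\delta'}-1\rangle=R^{-1/2}S_{\bar Z}(1)X_i+\big[T_{\psi_i}(\bar Z)+\langle\rho_{\bar Z},f\rangle\big].
\end{equation}
The difference of the two kernels has mean zero and is supported in a cap of radius $C\delta$. The Poincar\'e inequality on that cap gives $\|f\|_{-1}+\delta\|f\|_0\le C\delta/\delta'$. So the bracket is centred and, by Proposition~\ref{Prop:stable}, $C(\log R)^{1/4}$-stable. By Lemma~\ref{Le:conc} and a union bound, with probability tending to one it is $O(R^{-1/2}(\log R)^{3/4})$ for all pairs $(y,x_i)$.

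For $|u-y|\le\delta'$, the left-hand side of \eqref{eq:compare} differs from $\rho_{\bar Z}(u)-1$ by $O(\delta'\sqrt H)$, which is of the same order. Since $S_{\bar Z}(1)\to1$, the result follows from \eqref{eq:maxX}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:max} for $d\ge4$]
Put $\eps:=(\log R/R)^{2/(d+1)}$, so that $H=C_0\eps$ and $R\eps^{1+n/2}=\log R$. Define
\begin{equation}\label{eq:E}
\cE(b):=\frac{2\kappa_n}{n+2}\,\beta^{-n/2}\,b^{1+n/2},\qquad I(b):=\frac{\cE(b)}{d\kappa_d}.
\end{equation}
The constant in \eqref{eq:cd} is characterised by $I(c_d)=n/(n+2)$.

For $x\in\SSS$, identify $x^\perp$ with $\RR^n$ and put $u_x(y):=(x+\sqrt\eps\,y)/|x+\sqrt\eps\,y|$. Locally uniformly,
\[
u_x(y)\cdot u_x(q)=1-\tfrac\eps2|y-q|^2+o(\eps),\qquad\sigma(du)=(1+o(1))\frac{\eps^{n/2}}{d\kappa_d}\,dy.
\]

\emph{Step 1: the boundary is flat near a given point.} For fixed $\eta>0$, the value $\rho(u)-1$ is within $C\eta\eps$ of $\langle\rho,k_{u,\eta\sqrt\eps}-1\rangle$ on $\cN_H$. This average is $\Lambda$-stable with $\Lambda/\sqrt R=C_\eta\,\eps/\sqrt{\log R}$. By Lemma~\ref{Le:conc}, $(\rho_{\bar Z}(u)-1)/\eps\to0$ in probability. By \eqref{eq:lip} there is therefore $M_R\to\infty$ such that, with probability tending to one,
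\[
\bar Z\in\cN_H\quad\text{and}\quad|\rho_{\bar Z}(u_x(y))-1|\le\eps/M_R\ \text{ for all }|y|\le M_R.
\]
We call such a shape \emph{flat at $x$}. The probability does not depend on $x$. By \eqref{eq:normal}, a flat shape satisfies
\begin{equation}\label{eq:flat}
h(u)=1+o(\eps),\qquad|\nu-u|=o(\sqrt\eps),
\end{equation}
for $u=u_x(y)$ and every normal $\nu$ at $\rho(u)u$, locally uniformly in $y$.

\smallskip
\emph{Step 2: the upper bound.} Let $\mathcal G$ be the set of $K\in\cN_H$ with $\|\tilde\rho_K\|_{-d}\le R^{-1/2}(\log R)^{1/4}$. By Theorem~\ref{Th:field}, $\PP_R(\bar Z\in\mathcal G)\to1$. Fix $x\in\SSS$, $b>0$ and $0<\theta<I(b)$, and put
\[
\cA_0:=\{K\in\mathcal G\text{ flat at }x\},\qquad\cA_1:=\{K\in\mathcal G:\rho_K(x)\ge1+b\eps\text{ or }h_K(x)\le1-b\eps\}.
\]
We claim that for large $R$
\begin{equation}\label{eq:onepoint}
\PP_R(\bar Z\in\cA_1)\le R^{-\theta}.
\end{equation}
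Suppose that this fails along a sequence. Apply Lemma~\ref{Le:PL}(ii) with $s:=(\log R)^{-1/2}$. It gives $K_0\in\cA_0$ and $K_1\in\cA_1$ with
\[
\df_s(K_0,K_1)\le(\theta+o(1))\,s\,\eps^{1+n/2}.
\]
By concavity, $\df\le\df_s/(2s)\le C\eps^{1+n/2}$. Proposition~\ref{Prop:stable}(iii) and the definition of $\mathcal G$ then give $\|\rho_1-\rho_0\|_0^2=o(\eps^{1+n/2})$.

Let $\rho_*:=(1-s)\rho_0+s\rho_1$. We have $\rho_s\ge\rho_*$ and $\int\rho_*^d\ge1-Cs\|\rho_1-\rho_0\|_0^2$. Since $\int\rho_s^d=(1+\df_s)^d$, it follows that
\begin{equation}\label{eq:gain}
\int(\rho_s-\rho_*)\le(\theta+o(1))\,s\,\eps^{1+n/2}.
\end{equation}
If $\nu$ is a normal of $K_s$ at $\rho_s(u)u$, then
\[
\rho_s(u)=\frac{(1-s)h_0(\nu)+sh_1(\nu)}{u\cdot\nu}\ge(1-s)\rho_0(u)+sh_1(\nu).
\]
The body $K_s$ is within $O(s\eps)=o(\eps)$ of $K_0$, so it also satisfies \eqref{eq:flat}. By \eqref{eq:lip}, we get
\begin{equation}\label{eq:local}
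\rho_s-\rho_*\ge s\,(h_1-\rho_1-o(\eps))\qquad\text{at }u_x(y),\text{ locally uniformly in }y.
\end{equation}

Along a subsequence, $(\rho_1\circ u_x-1)/\eps$ and $(h_1\circ u_x-1)/\eps$ converge locally uniformly to bounded Lipschitz functions $\phi$ and $w$. From $\rho_1(u)\,u\cdot u'\le h_1(u')$ we get $\phi(y)\le w(q)+|y-q|^2/2$. Also $\phi(0)\ge b$ or $w(0)\le-b$. For fixed $M\ge1$, Proposition~\ref{Prop:stable}(i) and \eqref{eq:kernel} give
\[
|\langle\rho_1-\rho_0,k_{x,M\sqrt\eps}-1\rangle|\le C(M\sqrt\eps)^{1-n/2}\sqrt{\df}\le CM^{1-n/2}\eps,
\]
with $C$ independent of $M$. As $K_0$ is flat and $n\ge3$, it follows that $M^{-n}\int\phi(y)k(|y|/M)\,dy\to0$ as $M\to\infty$. Thus Lemma~\ref{Le:var}(i) gives $\int(w-\phi)\ge\cE(b)$. But \eqref{eq:gain} and \eqref{eq:local} give $\int(w-\phi)\le d\kappa_d\theta<\cE(b)$. This contradiction proves \eqref{eq:onepoint}.

If $b>c_d$, we may take $\theta>n/(n+2)$. By isotropy, \eqref{eq:onepoint} can be summed over an $\eta\sqrt\eps$-net of $\SSS$ with $O(R^{n/(n+2)})$ points. Since $\min h=\min\rho$, we obtain $\|\rho_{\bar Z}-1\|_\infty\le(b+C\eta)\eps$ with probability tending to one. This is the upper bound.

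\smallskip
\emph{Step 3: the lower bound.} Fix a sign and $0<b<b'<b''<c_d$. Let $E$ be the event that
\[
\bar Z\in\cN_H,\qquad|c(Z)|\le\tfrac12v(Z),\qquad1\le v(Z)\le1+\frac{\sqrt{\log R}}R,\qquad\max_U\pm(\rho_{\bar Z}-1)\le b\eps.
\]
The first and third conditions have $\PP_R$-probability tending to one. Given the others, the second has probability $2^{-d}$. So it suffices to show that $\PP_R(E)\to0$. We do this by creating a dent or a peak at each of many places.

By Lemma~\ref{Le:var}(ii), there is a continuous, compactly supported $\psi$ on $\RR^n$ such that the function $\check\psi(y):=\min_q(\psi(q)+|y-q|^2/2)$ satisfies
\[
\pm\check\psi(0)\ge b',\qquad\int(\psi-\check\psi)\le\cE(b'').
\]
For $x\in U$, define $\psi^x$ on $\SSS$ by $\psi^x(u_x(y)):=\eps\psi(y)$, and by zero elsewhere. Let $E_x$ be the part of $E$ on which $\bar Z$ is flat at $x$.

On $E_x$, let $Z'$ be the zero cell of $\XX+\psi^x$. Let $\rho$ and $\rho'$ be the radial functions of $Z-c(Z)$ and $Z'-c(Z)$. If the hyperplanes of $\XX$ have normals $u_j$ and distances $t_j$ from $c(Z)$, then
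\[
\rho(u)=\min_j\frac{t_j}{(u\cdot u_j)_+},\qquad\rho'(u)=\min_j\frac{t_j+\psi^x(u_j)}{(u\cdot u_j)_+}.
\]
Both are $1+O(\eps)$ and $t_j\ge1-H$, so the minima are attained with $|u_j-u|\le C\sqrt\eps$. Hence $\rho'=\rho$ at distance more than some $C_1\sqrt\eps$ from $x$. Near $x$, flatness gives $t_j\ge1-o(\eps)$. By \eqref{eq:flat}, the facet hit by the ray in direction $u_x(q)$ has $t_j=1+o(\eps)$ and $|u_j-u_x(q)|=o(\sqrt\eps)$. Therefore
\[
\rho'(u_x(y))=1+\eps\big(\check\psi(y)+o(1)\big)\qquad\text{locally uniformly.}
\]
It follows that $|c(Z')-c(Z)|=O(\eps^{1+n/2})$ and
\begin{equation}\label{eq:newvol}
v(Z')=1+\frac{\log R}R\Big(\frac1{d\kappa_d}\int\check\psi+o(1)\Big).
\end{equation}
All error terms here are deterministic and uniform in $x$.

In particular $\rho_{\bar Z'}=\rho'+o(\eps)$ and $\rho_{\bar Z}=\rho+o(\eps)$. As $b'>b$, the maximum of $\pm(\rho_{\bar Z'}-1)$ over $U$ is attained only within $C_1\sqrt\eps$ of $x$. Let $x$ range over a $3C_1\sqrt\eps$-separated subset of $U$ with $R^{n/(n+2)-o(1)}$ points. Then the shifted events $E_x+\psi^x$ are disjoint, and \eqref{eq:newvol} holds on each of them. By \eqref{eq:shift} and Lemma~\ref{Le:PL}(i),
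\[
\sum_x\PP(E_x)=\sum_xe^{R\int\psi^x}\,\PP(E_x+\psi^x)\le R^{\frac1{d\kappa_d}\int(\psi-\check\psi)+o(1)}\,\PP(v(Z)\ge1).
\]
Since $\PP_R(E)\le\PP_R(E_x)+o(1)$ uniformly in $x$, we conclude that
\[
\PP_R(E)\le R^{I(b'')-n/(n+2)+o(1)}+o(1)\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:radii}]
Since $v(Z_R)-R$ is tight, it is enough to study $\bar Z$ under $\PP_R$.

Let $d=2$. With $h=h_{\bar Z}$ we have $r_+(\bar Z)-1=\cM(h-1)$ and $1-r_-(\bar Z)=\cM(1-h)$. By \eqref{eq:normal} and tightness in $C(\SSS)$, $\sqrt R\,\|h-\rho_{\bar Z}\|_\infty\to0$ in probability. Moreover $\sqrt R\,H^2\to0$. As $\cM$ is $1$-Lipschitz,
\begin{equation}\label{eq:planar}
\pm\sqrt R\,\big(r_\pm(\bar Z)-1\big)-\cM(\pm\Xi_R)\longrightarrow0\qquad\text{in probability.}
\end{equation}
Now (i) follows from Theorem~\ref{Th:field}.

Let $d\ge3$. Proposition~\ref{Prop:max} gives $d_{\mathrm H}(\bar Z,B)=\|\rho_{\bar Z}-1\|_\infty=(1+o(1))\Theta_R/R$ in probability. This also bounds $1-r_-$ and $r_+-1$ from above. For the converse, fix finitely many caps such that every cap of angular radius $\pi/4$ contains one of them. If $\bar Z\subset x+rB$, one of these caps lies in $\{u\cdot x\le0\}$, and on it $r\ge\rho(u)$. If $x+rB\subset\bar Z$, take a cap within angle $\pi/4$ of $x$, or any of them if $x=0$. For $u$ in this cap, a normal $\nu$ at $\rho(u)u$ has $\nu\cdot x\ge0$ by \eqref{eq:normal}, so that $r\le h(\nu)\le\rho(u)$. Proposition~\ref{Prop:max} for these caps proves (ii).
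\end{proof}

\section{Asymptotics for the largest cell in a window}\label{sec:window}
We return to unit intensity, and use the following consequence of \cite[Theorem 2]{Ot}. If the number of cells with incentre in $\mathbf W_\lambda$ and volume above a threshold has a mean converging to $\tau\in(0,\infty)$, then it converges in distribution to a Poisson variable with mean $\tau$.

\begin{proof}[Proof of Theorem~\ref{Th:window}]
The inradius of $\cC$ is standard exponential (see \cite[Section 10.4]{SW}). By \cite[Theorem 1.4]{BCR}, $\PP(\int h_{\cC}>x)\le\exp(-x+Cx^{n/(n+2)})$. Since $r_-\le v\le\int h$ by Urysohn's inequality,
\begin{equation}\label{eq:a}
a:=a_\lambda=\log\lambda+O\big((\log\lambda)^{n/(n+2)}\big).
\end{equation}
By Theorem~\ref{Th:field}, the mean number of cells in the window with $v\ge a+y$ tends to $e^{-y}$ for each $y\in\RR$. Otto's theorem then gives $v(C_\lambda)-a\to\mathsf G$. By a first moment bound, any translation invariant property which holds for $Z_{a+y}$ with probability tending to one, for every $y$, also does so for $C_\lambda$. This transfers Theorem~\ref{Th:radii}(ii) and \eqref{eq:planar} to $C_\lambda$, with $R=a$. The error in \eqref{eq:a} is negligible on the scales of Theorem~\ref{Th:radii}, so we may take $R=\log\lambda$. It remains to prove the joint convergence.

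Fix $y_0$. Let $K$ be the typical cell conditioned on $v\ge a+y_0$, with its incentre placed uniformly in $\mathbf W_\lambda$. Let $\XX'$ be an independent copy of $\XX$, with largest cell $C'$ in the window. By the Mecke formula, the Palm version of the process at the cell $K$ consists of the facet hyperplanes of $K$ and the hyperplanes of $\XX'$ which miss $K$. In this process $C'$ is still a cell, unless a facet hyperplane of one of $K,C'$ meets the other.

With probability tending to one, both bodies have diameter at most $3a$ and at most $a^2$ facets. Indeed, if a zero cell of this diameter has more facets, then a Poisson variable of mean $3a$ exceeds $a^2$, which has probability $o(p(a))$. Given these bounds, the exceptional event confines the incentre of $K$ to $2a^2$ slabs of width $3a$. It therefore has probability $O(a^3\lambda^{-1/d})+o(1)=o(1)$.

Write $\Psi(K):=(v(K)-a,\Xi(K))$. For every closed set $\mathcal F$, we obtain
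\[
\PP\big(\Psi(C_\lambda)\in\mathcal F,\ v(C_\lambda)\ge a+y_0\big)\le e^{-y_0}\,\PP\big(\Psi(K)\in\mathcal F,\ v(C')\le v(K)\big)+o(1).
\]
By Theorem~\ref{Th:field} and independence, the upper limit of the right-hand side is at most
\[
\int_{y_0}^\infty e^{-y}e^{-e^{-y}}\,\PP\big((y,\Xi)\in\mathcal F\big)\,dy\le\PP\big((\mathsf G,\Xi)\in\mathcal F\big).
\]
We let $y_0\to-\infty$ and apply the portmanteau theorem.
\end{proof}

\appendix
\section{Technical lemmas}
The first lemma was used in Proposition~\ref{Prop:gauss}. For a simple polytope, $\partial_\psi$ is the derivative obtained by moving each facet with normal $u$ outwards at speed $\psi(u)$.

\begin{Le}\label{Le:second}
Let $P\in\cK_{5H}$ be a simple polytope. For fixed smooth $\psi$ and $\chi$,
\[
|\partial_\psi S_P(\chi)+Q(\psi,\chi)|\le CH.
\]
If $d=3$ and each of $\psi,\chi$ is either the constant $1$ or a function $\psi_{x,\sqrt H}$, then the left-hand side is at most $C$.
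\end{Le}

The second was used in Proposition~\ref{Prop:max}. Recall $\cE$ from \eqref{eq:E}, and that $\check\psi(y)=\min_q(\psi(q)+|y-q|^2/2)$.

\begin{Le}\label{Le:var}
Let $n\ge3$ and $b>0$.
\begin{enumerate}[(i)]
\item Let $\phi,w$ be bounded Lipschitz functions on $\RR^n$ with $\phi(y)\le w(q)+|y-q|^2/2$ for all $y,q$. Suppose that $M^{-n}\int\phi(y)k(|y|/M)\,dy\to0$ as $M\to\infty$. If $\phi(0)\ge b$ or $w(0)\le-b$, then $\int(w-\phi)\ge\cE(b)$.
\item For $0<b'<b$ there are continuous, compactly supported functions $\psi_\pm$ with $\pm\check\psi_\pm(0)\ge b'$ and $\int(\psi_\pm-\check\psi_\pm)\le\cE(b)$.
\end{enumerate}
\end{Le}

\begin{proof}[Proof of Lemma~\ref{Le:second}]
Let $V$ be the mixed volume, normalised by $V(B,\dots,B)=1$. We extend it multilinearly to differences of support functions, which include all smooth functions (see \cite[Chapter 5]{Sch}). It is the integral of its first argument against the mixed area measure $S(\cdot)$ of the others. With $h=h_P$, and $[j]$ denoting $j$ repetitions,
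\[
S_P(\chi)=V(\chi,h[n]),\qquad-Q(\psi,\chi)=nV(\psi,\chi,1[n-1]).
\]
A small displacement of the facets preserves the normal fan of $P$. The new support function is $h+s\hat\psi$, where $\hat\psi$ is linear on each normal cone and agrees with $\psi$ at the facet normals. Hence
\begin{equation}\label{eq:mixed}
\frac{\partial_\psi S_P(\chi)+Q(\psi,\chi)}n=V(\hat\psi-\psi,\chi,h[n-1])+\sum_{j=0}^{n-2}V(h-1,\psi,\chi,h[j],1[n-2-j]).
\end{equation}
By \eqref{eq:normal}, each normal cone meets $\SSS$ in a set of diameter $O(\sqrt H)$. Write a unit vector of such a cone as $u=\sum t_iu_i$ in terms of its facet normals, with $t_i\ge0$ and $\sum t_i\le2$. Then
\[
|\hat\psi(u)-\psi(u)|=\Big|\sum_it_i\big(\psi(u_i)-D\psi(u)\cdot u_i\big)\Big|\le CH\sup_{|u'-u|\le C\sqrt H}|D^2\psi(u')|.
\]
For fixed $\psi$ and $\chi$, the first argument of each term of \eqref{eq:mixed} is thus $O(H)$. The measures have bounded total variation, which proves the first claim.

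Now let $d=3$ and $\delta=\sqrt H$. By \eqref{eq:log}, $|D^2\psi|\le C\omega_x^2$ and $|D^2\chi|\le C\omega_y^2$ for some $x,y$. The sum in \eqref{eq:mixed} has one term, and
\[
|V(h-1,\psi,\chi)|\le CH\int\omega_x^2\omega_y^2\le CH\delta^{-2}\le C.
\]
For smooth support functions $h$, monotonicity of mixed discriminants gives $|S(\chi,h)|\le|D^2\chi|\,S(1,h)$. This extends to $h_P$ by weak continuity. So the first term of \eqref{eq:mixed} is at most $CH\int(\omega_x^4+\omega_y^4)\,dS(1,h)$ in absolute value. This is bounded, because
\[
\int\omega_x^4\,dS(1,h)=\int\omega_x^4+\frac12\int(h-1)(\Delta+2)\omega_x^4\le C\delta^{-2}+CH\delta^{-4}\le C/H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Le:var}]
For $a>0$ put $Ty:=y\,(1-a^n/|y|^n)_+^{1/n}$, and let $B_M$ be the centred ball of radius $M$ in $\RR^n$. The map $T$ sends $B_a$ to $0$. It maps $B_M\setminus B_a$ onto $B_{M'}\setminus\{0\}$ preserving volume, where $M'^n=M^n-a^n$. The cost $J(a):=\frac12\int|y-Ty|^2dy$ is finite since $n\ge3$. Differentiating and substituting $t=|Ty|$ gives
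\[
J'(a)=n\kappa_na^{n-1}\int_0^\infty\big((t^n+a^n)^{1/n}-t\big)\,dt=n\kappa_n\beta a^{n+1}.
\]
So $J(a)=\frac n{n+2}\kappa_n\beta a^{n+2}$. We choose $a:=\sqrt{b/\beta}$, for which $\kappa_na^nb-J(a)=\cE(b)$.

\smallskip
(i) We have $w\ge\phi$, and may assume that $\int(w-\phi)<\infty$. Then the averages of $w$ against the kernel also tend to $0$. Suppose that $w(0)\le-b$. From $\phi(y)\le w(Ty)+|y-Ty|^2/2$ we get
\begin{equation}\label{eq:calib}
\int_{B_M}(w-\phi)\ge-\kappa_na^nw(0)-\frac12\int_{B_M}|y-Ty|^2dy+\int_{B_M\setminus B_{M'}}w.
\end{equation}
The shell has volume $\kappa_na^n$ and its thickness tends to $0$. So the last term is $\kappa_na^n$ times the mean of $w$ on $\partial B_M$, up to $o(1)$. The upper limit of these means is nonnegative, since the kernel averages tend to $0$. This gives $\int(w-\phi)\ge\cE(b)$.

If $\phi(0)\ge b$, we use $w(y)\ge\phi(Ty)-|y-Ty|^2/2$ instead. This gives \eqref{eq:calib} with $-\phi$ in place of $w$ on the right, and we conclude in the same way.

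\smallskip
(ii) Put
\[
w(q):=-\int_{|q|}^\infty\big((t^n+a^n)^{1/n}-t\big)\,dt.
\]
Then $w(0)=-b$ and $w\to0$ at infinity. The function $w(q)+|q|^2/2$ is convex, and $y$ is a subgradient of it at $Ty$. Hence $\check w(y)=w(Ty)+|y-Ty|^2/2$. So \eqref{eq:calib} is an equality for $\phi=\check w$, and $\int(w-\check w)=\cE(b)$.

Let $\psi_-:=\min(w+b-b',0)$. It has compact support, and $\check\psi_-(0)\le\psi_-(0)=-b'$. The quantity
\[
w(y)-\check w(y)=\max_q\big(w(y)-w(q)-|y-q|^2/2\big)
\]
does not increase when $w$ is composed with a nondecreasing $1$-Lipschitz map. Thus $\int(\psi_--\check\psi_-)\le\cE(b)$.

Finally put $\psi_+:=-\check\psi_-$, which is also continuous and compactly supported. From $\check\psi_-(q)\le\psi_-(y)+|y-q|^2/2$ we get $\check\psi_+\ge-\psi_-$. Hence $\check\psi_+(0)\ge b'$ and $\psi_+-\check\psi_+\le\psi_--\check\psi_-$.
\end{proof}

\begin{thebibliography}{99}
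\small
\bibitem{BL} S.~G. Bobkov and M.~Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{BCR} G.~Bonnet, P.~Calka and M.~Reitzner. Cells with many facets in a Poisson hyperplane tessellation. \emph{Adv. Math.} 324 (2018). arXiv:1608.07979.
\bibitem{CS} P.~Calka and T.~Schreiber. Limit theorems for the typical Poisson--Voronoi cell and the Crofton cell with a large inradius. \emph{Ann. Probab.} 33 (2005).
\bibitem{Cha} S.~Chatterjee. An error bound in the Sudakov--Fernique inequality. Preprint (2005).
\bibitem{CH} N.~Chenavier and R.~Hemsley. Extremes for the inradius in the Poisson line tessellation. \emph{Adv. Appl. Probab.} 48 (2016).
\bibitem{Co} A.~Colesanti. From the Brunn--Minkowski inequality to a class of Poincar\'e-type inequalities. \emph{Commun. Contemp. Math.} 10 (2008).
\bibitem{DRZ} J.~Ding, R.~Roy and O.~Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45 (2017). arXiv:1503.04588.
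\bibitem{DH} R.~Dobrushin and O.~Hryniv. Fluctuations of the phase boundary in the 2D Ising ferromagnet. \emph{Comm. Math. Phys.} 189 (1997).
\bibitem{HC} H.~J. Hilhorst and P.~Calka. Random line tessellations of the plane: statistical properties of many-sided cells. \emph{J. Stat. Phys.} 132 (2008).
\bibitem{HJKP} F.~den Hollander, S.~Jansen, R.~Koteck\'y and E.~Pulvirenti. The Widom--Rowlinson model: mesoscopic fluctuations for the critical droplet. arXiv:1907.00453.
\bibitem{HRS} D.~Hug, M.~Reitzner and R.~Schneider. The limit shape of the zero cell in a stationary Poisson hyperplane tessellation. \emph{Ann. Probab.} 32 (2004).
\bibitem{HS1} D.~Hug and R.~Schneider. Asymptotic shapes of large cells in random tessellations. \emph{Geom. Funct. Anal.} 17 (2007).
\bibitem{HS2} D.~Hug and R.~Schneider. Typical cells in Poisson hyperplane tessellations. \emph{Discrete Comput. Geom.} 38 (2007).
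\bibitem{JTX} T.~Jin, X.~Tu and J.~Xiong. Sharp global Alexandrov estimates and entire solutions of Monge--Amp\`ere equations. arXiv:2602.06477.
\bibitem{Jo} K.~Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91 (1998).
\bibitem{KM} A.~V. Kolesnikov and E.~Milman. Local $L^p$-Brunn--Minkowski inequalities for $p<1$. \emph{Mem. Amer. Math. Soc.} 277 (2022).
\bibitem{Ko} I.~N. Kovalenko. A proof of a conjecture of David Kendall on the shape of random polygons of large area. \emph{Cybernet. Systems Anal.} 33 (1997).
\bibitem{Ma} B.~Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem{Mi} R.~E. Miles. A heuristic proof of a long-standing conjecture of D.~G. Kendall concerning the shapes of certain large random polygons. \emph{Adv. Appl. Probab.} 27 (1995).
\bibitem{NPV} I.~Nourdin, G.~Peccati and F.~Viens. Comparison inequalities on Wiener space. \emph{Stochastic Process. Appl.} 124 (2014).
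\bibitem{Ot} M.~Otto. Extremal behavior of large cells in the Poisson hyperplane mosaic. \emph{Electron. J. Probab.} 28 (2023). arXiv:2106.14823.
\bibitem{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press, 2014.
\bibitem{SW} R.~Schneider and W.~Weil. \emph{Stochastic and Integral Geometry}. Springer, 2008.
\end{thebibliography}

\end{document}
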